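\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\D{{\mathcal D}}
\def\e{\varepsilon}
\def\p{\partial}
\def\tp{\tilde\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[M--curves and KP II with small dispersion]{M--curves and finite--gap asymptotics for the KP II equation with small dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Real regular finite--gap solutions of the KP II equation are associated with M--curves. Modulation theory predicts that they describe the oscillations created by small dispersion after wave breaking. We prove a theorem of this kind for the Cauchy problem on the plane, in arbitrary genus.

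By \cite{QR1}, the tau function of a smooth compactly supported datum is a partition function of non--intersecting paths with positive weights. We assume that the limit shape of these paths is regular and has $g$ holes, and we add to the datum a smooth random function of vanishing amplitude. Then, on the scale of the dispersion, the solution is asymptotic with all its derivatives to a theta--functional solution. Its spectral curve is the M--curve of genus $g$ obtained by doubling the region filled by the paths. We also show that every genus occurs.

\medskip\noindent{\sc 2020 MSC.} 37K10, 35Q53, 14H70, 60B20.

\noindent{\sc Keywords.} KP II equation, M--curves, small dispersion, non--intersecting paths, total positivity, Fay identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Total positivity governs the real regular solutions of the Kadomtsev--Petviashvili II equation
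\begin{equation}\label{KP}
(4u_t-6uu_x-\e^2u_{xxx})_x=3u_{yy}.
\end{equation}
Regular multi--line solitons correspond to points of totally non--negative Grassmannians \cite{KW}. Among the finite--gap solutions \cite{Kr1}, the real regular ones correspond to M--curves \cite{DN}. Planar networks connect the two families. They parametrize the Grassmannian data \cite{Pos} by sums over non--intersecting flows \cite{Tal}. Abenda and Grinevich \cite{AG} extended these sums to internal edges, in order to place the KP divisor on a reducible M--curve whose ovals correspond to the faces of the network (see also \cite{AG3}). In that theory the curve is built into the solution from the start. Here we ask whether the KP II evolution creates M--curves by itself, out of smooth data without oscillations.

This is expected to happen as $\e\to0$, after the breaking time. For the Korteweg--de Vries equation, Lax and Levermore \cite{LL} found the weak limit, and theta--functional asymptotics were obtained in \cite{Ven,DVZ}. These works replace the datum by a semiclassical approximation. For KP, the modulation equations for finite--gap solutions go back to Krichever \cite{Kr2}, and the oscillations have been studied formally and numerically \cite{KSM,DGK,ABW}. Recently Quastel and Rodriguez \cite{QR1} wrote the solution of the Cauchy problem for \eqref{KP} as an integral over the Airy line ensemble. This is a continuous counterpart of a sum over flows, in which the datum plays the role of the edge weights. In \cite{QR2} they deduced the weak limits of $u$ and $u^2$ from the limit shape of the paths. As they point out, their theorem does not determine the waveform or the wavelength of the oscillations.

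\smallskip

\textbf{Main results.} Fix a datum $u_0\in C_c^\infty(\R^2)$ and a point $(x,y,t)$ with $t>0$. The paths fill a region $L$ of the plane, which carries a natural complex structure. Suppose that the limit shape is regular (Definition \ref{def:reg}) and that $L$ has $g$ holes. Its double $\Gamma$ is then an M--curve of genus $g$, whose ovals correspond to the $g+1$ faces left empty by the flow. We prove that:
\begin{enumerate}
\item After a smooth random modification of $u_0$ of vanishing amplitude, the solution near $(x,y,t)$ is asymptotic at scale $\e$ to a real regular finite--gap solution with spectral curve $\Gamma$ (Theorem \ref{thm:main}). The waveform, the wave vectors, the frequencies and the additive constant are all determined by $L$;
\item Regular limit shapes exist in every genus (Theorem \ref{thm:genus}).
\end{enumerate}

The proof has three steps. A Cram\'er--Rao inequality bounds the fluctuations of the paths from below by a Gaussian free field on $L$. Convexity of the free energy shows that this bound is attained in all but $g$ directions. Finally, the Fay identity for KP tau functions forces the remaining function of $g$ variables to be the theta function of $\Gamma$.

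Several ideas are borrowed. The complex Burgers equation and its conformal structure come from \cite{Mat,KO}. Theta functions are known to describe fluctuations in multi--cut matrix models \cite{BDE,BG} and in periodic dimer models \cite{BN}. Lower bounds obtained by deforming a configuration go back to \cite{MW}, and transport is a standard tool for log--gases \cite{BLS}. The use of a small random perturbation together with convexity is familiar from spin glasses \cite{GG}.

\smallskip

\textbf{Final remarks and open problems.} Theorem \ref{thm:main} falls short of the full prediction in three respects. Regularity of the limit shape is a hypothesis: we expect it to hold at generic points for generic data, but we do not prove this. The random modification is arbitrarily small in $C^\infty$, but our proof needs it. Lastly, we obtain neither the phase of the theta function nor a rate of convergence.

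\section{Airy lines, regular limit shapes and M--curves}\label{sec:def}

This Section introduces the paths and the curve, and states the results. The following conventions are in force:
\begin{enumerate}
\item $(X,Y)$ are coordinates in the plane of the paths, and $\int$ without a domain is the integral over this plane;
\item $\xi=X+Y^2$, $r=|Y|+|\xi|^{1/2}$, $a_+=\max(a,0)$ and $\rho_0=(-\xi)_+^{1/2}/\pi$.
\end{enumerate}

\subsection{The path representation}

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble \cite{CH}, with diffusion coefficient $2$. Put $X_i(Y)=\e^{2/3}\mathcal A_i(\e^{-1/3}Y)-Y^2$ and
\[
\ell(w)=\sum_i\int_\R w(X_i(Y),Y)\,dY,\qquad Z[V]=\E\,e^{\ell(V)/\e},\qquad F_\e(V)=\e^2\log Z[V].
\]
We write $\E_V$ and $\Var_V$ for the law with density $e^{\ell(V)/\e}/Z[V]$, and $\ell^\circ(w)$ for $\ell(w)$ minus its mean. The function $F_\e$ is convex. Its first two derivatives in the direction $w$ are $\e\E_V\ell(w)$ and $\Var_V\ell(w)$. For $p=(x,y,t)$ with $t>0$ set
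\[
V^p(X,Y)=\lambda^2V(x+\lambda X,\,y+\lambda^2Y),\qquad\lambda=(3t)^{1/3}.
\]

\begin{theorem}\label{thm:QR}\textbf{Path representation and limit shape \cite{QR1,QR2}.} Let $V\in C_c^\infty(\R^2)$ be real.
\begin{enumerate}
\item The global $L^2$ solution of \eqref{KP} with datum $V$ is $u(p)=2\e^2\p_x^2\log Z[V^p]$ for $t>0$.
\item As $\e\to0$, $F_\e(V)$ tends to the maximum of $\int V\rho-\mathcal B(\rho,j)$, where
\[
\mathcal B(\rho,j)=\int\Big[\frac{j^2}{4\rho}+\frac{\pi^2}3\rho^3+\xi\rho+\frac2{3\pi}(-\xi)_+^{3/2}\Big].
\]
The maximum is taken over pairs with $\rho\ge0$ and $\rho_Y+j_\xi=0$ in the coordinates $(\xi,Y)$. It is attained at exactly one pair, called the limit shape.
\end{enumerate}
\end{theorem}

These are formula (1.4) and Theorem 1.2 of \cite{QR2}, whose variables $(\phi,r,x,t)$ are our $(-u,-x,y,3t)$. Equation \eqref{KP} is invariant under $u\mapsto\lambda^2u(x_0+\lambda x,y_0+\lambda^2y,\lambda^3t)$. We may therefore assume that the point of observation is $p_0=(0,0,1/3)$, and we put $V=u_0=u_0^{p_0}$.

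\subsection{Regular limit shapes}

An M--curve $\Gamma$ of genus $g$ is a compact Riemann surface with an antiholomorphic involution $\iota$ which fixes $g+1$ ovals $b_0,\dots,b_g$. We denote by $\Gamma_+$ one of the two components of their complement.

\begin{definition}\label{def:reg}\textbf{Regular limit shape.} The limit shape of $V$ is regular of genus $g$ if there are an M--curve $\Gamma$ of genus $g$, a point $P_0\in b_0$, smooth maps $\Pi=(X,Y):\Gamma\setminus P_0\to\R^2$ and $k:\Gamma\setminus P_0\to\C$ with $\Pi\circ\iota=\Pi$ and $k\circ\iota=\bar k$, and a real locally Lipschitz function $\varphi$ on $\R^2$, such that:
\begin{enumerate}
\item[(R1)] $\Pi$ is proper, is injective on $\overline\Gamma_+\setminus P_0$, and maps $\Gamma_+$ diffeomorphically onto an open set $L$. It has a Whitney fold at all but finitely many points of the ovals. On $\Gamma_+$ we have $\im k>0$, and $dX+2k\,dY$ has type $(1,0)$;
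\item[(R2)] On $L$ the form $dS=k\,dX+(k^2+V)\,dY$ is closed, and its real part is $d\varphi$;
\item[(R3)] The function $W=V+\varphi_X^2-\varphi_Y$ is non--positive almost everywhere outside $L$, and $|W|^{-1/2}$ is locally integrable in $\R^2$;
\item[(R4)] $1/k$ is a local parameter at $P_0$. In the coordinates $(\xi,Y)$, the function $\tp=\varphi-XY-\frac23Y^3$ satisfies $\tp=O(r^{-1})$, $\tp_Y=O(r^{-2})$ and $\tp_\xi=O(r^{-3})$ as $r\to\infty$.
\end{enumerate}
\end{definition}

On $L$ we write $k=-v/2+i\pi\rho$, and we put $\rho=0$ outside $L$. Then $\rho=W_+^{1/2}/\pi$. Here $\rho$ is the density of the paths and $v$ is their velocity. The velocity in the coordinates $(\xi,Y)$ is $\tilde v=v+2Y=-2\tp_\xi$.

\begin{remark}
The complex Burgers equation in (R2) and the inequality in (R3) are the optimality conditions for Theorem \ref{thm:QR}(2). Indeed $(\rho,\rho\tilde v)$ is the limit shape, see Lemma \ref{lem:free}. Regularity means that there are finitely many holes, that $\rho$ vanishes like a square root except at finitely many points such as cusps, and that the inequality does not degenerate. For $V=0$ we have $k=Y+i\sqrt{-\xi}$, $\tp=0$ and $g=0$.
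\end{remark}

\subsection{The finite--gap solutions}

Complete $b_1,\dots,b_g$ to a canonical basis with cycles $a_l$, each formed by an arc in $\Gamma_+$ from $b_0$ to $b_l$ and its mirror image. Let $A$ be the Abel map based at $P_0$, normalized by $\oint_{a_l}dA=2\pi ie_l$. The matrix $B$ of its $b$--periods is real and negative definite, so
\[
\theta(z)=\sum_{n\in\mathbb Z^g}\exp\big(\tfrac12\,n\cdot Bn+n\cdot z\big)
\]
is positive on $\R^g$. Let $d\Omega_j$ be the differential with zero $a$--periods whose only pole is at $P_0$, where
\[
\Omega_j=k^j-\sum_{i\ge1}q_{ij}\,k^{-i}/i,
\]
and let $U_j\in\R^g$ be its vector of $b$--periods. With $z=1/k$, the Abel map and the prime form $E$ have the classical expansions \cite{Fay}
\begin{equation}\label{expand}
A=-\sum_jU_j\frac{z^j}j,\qquad E(z,z')=c(z)c(z')(z-z')\exp\sum_{i,j}q_{ij}\frac{z^iz'^j}{ij},
\end{equation}
where $c$ does not vanish. In particular the vectors $U_j$ span $\R^g$. For $z\in\R^g$, the function
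\[
u_\Gamma(s;z)=2\,\p_{s_1}^2\log\theta(z+s_1U_1+s_2U_2+s_3U_3)+2q_{11}
\]
is a real regular finite--gap solution of \eqref{KP} with $\e=1$ \cite{Kr1,DN}. If $g\ge1$, then $U_1\ne0$ and $u_\Gamma$ is not constant.

\begin{theorem}\label{thm:main}\textbf{Finite--gap asymptotics.} Let $u_0\in C_c^\infty(\R^2)$ be real, with a regular limit shape of genus $g$ at $p_0$. There is a random function $\Upsilon$, with values in a bounded subset of $C_c^\infty(\R^2)$, with the following property. Let $u_{\e,\delta}$ be the solution of \eqref{KP} with datum $u_0+\delta\Upsilon$. Then for every compact $\mathcal C\subset\R^3$, every $m$ and every $\vartheta>0$,
\[
\lim_{\delta\to0}\ \limsup_{\e\to0}\ \P\Big(\inf_{z\in\R^g}\big\|u_{\e,\delta}(p_0+\e\,\cdot\,)-u_\Gamma(\,\cdot\,;z)\big\|_{C^m(\mathcal C)}>\vartheta\Big)=0.
\]
\end{theorem}

The function $\Upsilon$ is given by \eqref{Ups} and does not depend on $\e$ or $\delta$. By a diagonal argument, one may also let $\delta$ tend to zero together with $\e$, sufficiently slowly.

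\begin{theorem}\label{thm:genus}\textbf{Every genus occurs.} For each $g\ge0$ there is a real $u_0\in C_c^\infty(\R^2)$ whose limit shape at $p_0$ is regular of genus $g$.
\end{theorem}

Until Section \ref{sec:ex} we fix a potential $V$ with a regular limit shape.

\section{The linear response on the M--curve}\label{sec:lin}

Put $\D=\p_Y-2k\p_X$, so that $df=f_X(dX+2k\,dY)+(\D f)\,dY$. A function on $L$ is holomorphic if and only if $\D f=0$, and (R2) gives $\D k=V_X$. The Dirichlet integral of a real function on $\Gamma_+$ is
\begin{equation}\label{Dir}
D(\eta)=\int_L\frac{|\D\eta|^2}{2\pi\rho}=\frac1\pi\int_L\Big[\frac{(\eta_Y+v\eta_X)^2}{2\rho}+2\pi^2\rho\,\eta_X^2\Big].
\end{equation}

Let $w$ be real and smooth, with compact support in $\overline L$. There is a unique closed smooth form $ds_w$ on $\Gamma$ with zero $a$--periods and with the same $(0,1)$--part as $w\,dY$. Thus $\D s_w=w$, and we normalize $s_w(P_0)=0$. By uniqueness, $\iota^*ds_w=\overline{ds_w}$. Hence $\eta_w=-\im s_w/\pi$ is single--valued on $\overline\Gamma_+$ and vanishes on all the ovals.

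\begin{definition}\textbf{The covariance form and the period map.} We set
\[
Q(w,w')=\int_Lw'_X\,\eta_w=\frac1\pi\int_Lw'\,\im\p_Xs_w,\qquad U(w)=-\Big(\oint_{b_l}ds_w\Big)_{l=1}^g\in\R^g,
\]
and $Q(w)=Q(w,w)$.
\end{definition}

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item $Q(w,w')=\pi D(\eta_w,\eta_{w'})$, and $Q(w)$ is the supremum of $2\int w_X\eta-\pi D(\eta)$ over $\eta\in C_c^\infty(L)$.
\item If $U(w)=0$, there are real $\chi_n\in C_c^\infty(\R^2)$ such that $w-\D\chi_n\to-i\pi\D\eta_w$ in $L^2(L,\rho^{-1}dX\,dY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\re s_w$, so that $w-\D\chi=-i\pi\D\eta_w$. For $\eta\in C_c^\infty(L)$ this gives
\[
\pi D(\eta_w,\eta)=\int_L\big(-w\eta_X+\chi_Y\eta_X-\chi_X\eta_Y\big)=\int_Lw_X\eta,
\]
because $d\chi$ is closed. Since $\eta_w\in H_0^1(\Gamma_+)$, part (1) follows by density.

If $U(w)=0$, then $\chi$ is a smooth $\iota$--invariant function on $\Gamma$. With an arbitrarily small change in Dirichlet norm, we can make it zero near $P_0$ and constant near each point of the ovals where $\Pi$ is not a fold. By Whitney's theorem on even functions \cite{Wh}, the new function is locally the pull--back of a smooth function on $\R^2$. A partition of unity yields $\chi_n$.
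\end{proof}

\section{The KP hierarchy as a family of potentials}\label{sec:hier}

Let $\mathcal S$ be the algebra of smooth functions which vanish for large $|Y|$ and for $X\ll0$, and are polynomial in $X$ for $X\gg0$. It is stable under differentiation and under integration from $X=-\infty$. Write $\p=\p_X$. The equation $\e\p_Y\mathcal L=[\e^2\p^2+V,\mathcal L]$ determines recursively a unique operator
\[
\mathcal L=\e\p+\tfrac12V(\e\p)^{-1}+\cdots
\]
whose lower coefficients belong to $\mathcal S$. They are polynomial in $\e$. Let $M_j$ be the differential part of $\mathcal L^j$. The commuting flows $\e\p_{t_j}\mathcal L=[M_j,\mathcal L]$ of the KP hierarchy \cite{Di} define a formal power series $V(t_1,t_2,\dots)$ with coefficients in $\mathcal S$, and
\begin{equation}\label{zc}
\e\,\p_{t_j}V=\e\,\p_YM_j-[M_2,M_j].
\end{equation}
We denote the value of $\p_{t_j}V$ at zero times by $K_j[V;\e]$. All of this applies to any potential in $C_c^\infty$.

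\begin{lemma}\label{lem:tau}\textbf{The formal tau function.} For every real $V\in C_c^\infty(\R^2)$, the formal power series $Z[V(\e s)]$ in $s=(s_1,s_2,\dots)$ is a tau function of the KP hierarchy. Its restriction to $(s_1,s_2,s_3)$ is the Taylor series of $Z[V^{p_0+\e s}]$.
\end{lemma}

\begin{proof}
Let $\mathsf a(X,Y)=\e^{-2/3}e^{(XY+2Y^3/3)/\e}\mathrm{Ai}(\e^{-2/3}\xi)$ and $\mathsf a_\lambda(X,Y)=\mathsf a(X+\lambda,Y)$. Let $\psi_\lambda$ be the solution of $\e\p_Y\psi=M_2\psi$ which equals $\mathsf a_\lambda$ for $Y\ll0$. The determinant formula in \cite[Section 1.1]{QR1} reads $Z[V]=\det(1+\mathcal F)$ on $L^2(\R_+)$, where for large $Y$
\[
\mathcal F(\lambda,\lambda')=\int_\R\mathsf a_\lambda(X,-Y)\,(\psi_{\lambda'}-\mathsf a_{\lambda'})(X,Y)\,dX.
\]
By truncation, the formula extends coefficientwise to formal perturbations of $V$ in $\mathcal S$. On the left one uses Lemma \ref{lem:tail}. On the right one uses the Duhamel expansion and the decay of $\mathrm{Ai}$, which also show that all coefficients of $\mathcal F$ are Schwartz functions on $\R_+^2$.

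We have $\e\p_{t_j}\psi_\lambda=M_j\psi_\lambda-(\e\p_\lambda)^j\psi_\lambda$. Indeed, by \eqref{zc} both sides solve the same inhomogeneous heat equation, and both vanish for $Y\ll0$. Since $M_j=(\e\p)^j$ for large $Y$, integration by parts gives
\begin{equation}\label{Fflow}
\e\,\p_{t_j}\mathcal F=\big((-\e\p_\lambda)^j-(\e\p_{\lambda'})^j\big)\mathcal F.
\end{equation}
Determinants of such kernels are tau functions \cite{PS}. In fact, if $\mathcal F$ is a finite sum of decaying exponentials, the determinant is a multi--soliton tau function. Such sums are dense in the Schwartz space, and the Hirota equations pass to the limit. Finally, the kernel representing $Z[V^p]$ in \cite{QR1} satisfies \eqref{Fflow} for $j=1,2,3$ with $(t_1,t_2,t_3)=p-p_0$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:res}\textbf{The periods of the flows.} Let $K_j=K_j[V;0]$, and let $\p_jK_i$ be the value of $\p_{t_i}\p_{t_j}V$ at zero times and $\e=0$. Then
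\[
U(K_j)=U_j,\qquad Q(K_i,K_j)+\int\rho\,\p_jK_i=q_{ij}.
\]
\end{lemma}

\begin{proof}
By (R4), $\xi$ is bounded above on $L$, so elements of $\mathcal S$ have compact support in $\overline L$. Let $M_j(\kappa)$ be the symbol of $M_j$ at $\e=0$. It is a real polynomial in $\kappa$, and \eqref{zc} becomes
\begin{equation}\label{dzc}
K_j=\p_YM_j-2\kappa\,\p_XM_j+V_X\,\p_\kappa M_j.
\end{equation}
The function $N_j=M_j(k)$ is smooth on $\Gamma\setminus P_0$, is real on the ovals, and equals $k^j$ near $P_0$. From \eqref{dzc} and $\D k=V_X$ we get $\D N_j=K_j$. Put $s=s_{K_j}$. Then $d(N_j-s)$ is holomorphic outside $P_0$, has zero $a$--periods and has the principal part of $d\Omega_j$. Hence $N_j-s=\Omega_j$. This gives $U(K_j)=U_j$, and $s=\sum_iq_{ij}k^{-i}/i$ near $P_0$.

Next let $\dot M=\p_{t_j}M_i$, and consider the smooth form
\[
\alpha=N_i\,(ds-K_j\,dY)+\int_0^k\dot M(\kappa)\,(dX+2\kappa\,dY)\,d\kappa.
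\]
Its first term equals $N_is_X(dX+2k\,dY)$ and has differential $-(K_is_X+N_i\p_XK_j)\,dX\wedge dY$. Differentiating \eqref{dzc} along the $j$--th flow, we find that the second term has differential
\[
-\big(k\,\p_jK_i-N_i\p_XK_j+\text{a real function}\big)\,dX\wedge dY.
\]
Therefore $\im d\alpha=-(K_i\im s_X+\pi\rho\,\p_jK_i)\,dX\wedge dY$. The form $\alpha$ is real along the ovals and equals $k^ids$ near $P_0$. On a large half--circle in the upper $k$--plane, $\im\int k^ids=-\pi q_{ij}$. Stokes' theorem on $\Gamma_+$ completes the proof.
\end{proof}

\section{A lower bound for the fluctuations}\label{sec:low}

In this Section and the next, derivatives are taken in the coordinates $(\xi,Y)$. There $W=V-\xi+\tp_\xi^2-\tp_Y$. On $L$ we have the equations
\begin{equation}\label{Euler}
\rho_Y+(\rho\tilde v)_\xi=0,\qquad\big(\tfrac12\rho\tilde v\big)_Y+\big(\tfrac12\rho\tilde v^2-\tfrac{2\pi^2}3\rho^3\big)_\xi=\rho\,(1-V_\xi).
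\end{equation}
The first is the imaginary part of (R2). The second follows from it by differentiating $W=\pi^2\rho^2$. Both hold in distributions on $\R^2$, by Stokes' theorem, because $\rho$ vanishes on the ovals.

\subsection{The dual functional}

Define
\[
J(V',\chi)=\int\Big[\frac2{3\pi}\big(V'-\xi+\chi_\xi^2-\chi_Y\big)_+^{3/2}-\frac2{3\pi}(-\xi)_+^{3/2}+\rho_0\chi_Y\Big].
\]
We use the inequality $|(a+d)_+^{3/2}-a_+^{3/2}-\frac32a_+^{1/2}d|\le Cd^2|a|^{-1/2}$ twice. With $a=-\xi$, it shows that the integrand is $O(r^{-5}+r^{-4}|\xi|^{-1/2})$ at infinity whenever $\chi$ obeys the bounds in (R4). This majorant is integrable at infinity. Cutting off and mollifying $\tp$, we therefore obtain $\tp_n\in C_c^\infty$ such that
\begin{equation}\label{approx}
J(V',\tp_n+\chi)\to J(V',\tp+\chi)\quad\text{for all }V',\chi\in C_c^\infty,
\end{equation}
and $\nabla\tp_n\to\nabla\tp$ boundedly almost everywhere. With $a=W$, the inequality, (R3) and dominated convergence give, for $w,\chi\in C_c^\infty$,
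\begin{equation}\label{second}
J(V+\delta w,\tp+\delta\chi)=J(V,\tp)+\delta\int w\rho+\frac{\delta^2}2\int_L\frac{|w-\D\chi|^2}{2\pi^2\rho}+o(\delta^2).
\end{equation}
The term linear in $\chi$ vanishes by \eqref{Euler}.

\subsection{A finite system of paths}

For $\omega>0$ let $H_1=-\e^2\p_\xi^2+\xi+\omega^2\xi^2$, and let $N$ be the number of its negative eigenvalues. Let $\Psi_0$ be the Slater determinant of the corresponding eigenfunctions, normalized and positive on the chamber $\xi_1>\dots>\xi_N$. Let $H$ be the sum of $N$ copies of $H_1$, shifted so that $H\Psi_0=0$. The ground state process of $H/\e$ is the eigenvalue process of a stationary Hermitian Ornstein--Uhlenbeck matrix. As $\omega\to0$ with $\e$ fixed, its curves converge to the curves $X_i(Y)+Y^2$ \cite{CH}. We keep the notations $Z$, $F_\e$, $\ell$ for this finite system.

Let $V'\in C_c^\infty$ and $H'=H-\sum_iV'(\xi_i,Y)$. Let $\Psi$ solve $\e\p_Y\Psi=-H'\Psi$ with $\Psi=\Psi_0$ for $Y\ll0$. Let $\Psi^*$ solve $\e\p_Y\Psi^*=H'\Psi^*$ with $\Psi^*=\Psi_0$ for $Y\gg0$. The density of the tilted paths at time $Y$ is $\Psi\Psi^*/Z[V']$. By the Feynman--Kac formula for the matrix process, $\Psi/\Psi_0$ and $\Psi^*/\Psi_0$ are smooth, bounded above and below, and have bounded derivatives. This justifies the integrations by parts below.

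Let $\Phi^2$ be a probability density on the chamber depending on $Y$, and let $\beta$ be a vector field with $\p_Y\Phi^2+\operatorname{div}(\Phi^2\beta)=0$. Take $Y_1$ larger than $|Y|$ on all the supports involved. Then, as in \cite{GM},
\begin{equation}\label{var}
\log Z[V']\ge-\frac1\e\int_{-Y_1}^{Y_1}\Big(\int\frac{\Phi^2|\beta|^2}4+(\Phi,H'\Phi)\Big)dY-\sum_{Y=\pm Y_1}\int\Phi^2\log\frac\Phi{\Psi_0},
\end{equation}
where the inner integrals are over the chamber. Equality holds for the \emph{optimal pair}
\[
\Phi^2=\Psi\Psi^*/Z[V'],\qquad\beta=\e\nabla\log(\Psi^*/\Psi).
\]
We only apply \eqref{var} to optimal pairs and to their images under diffeomorphisms. To prove it, put $G=\e\log(\Psi/\Phi)$. Integration by parts gives
\[
\frac d{dY}\int\Phi^2G=\int\Phi^2\big(|\nabla G|^2+\beta\cdot\nabla G\big)-(\Phi,H'\Phi).
\]
Complete the square, integrate in $Y$, and apply Jensen's inequality to $Z[V']=(\Psi_0,\Psi)$ at $Y=Y_1$. Both steps are equalities for the optimal pair.

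For the optimal pair put $\mu_i=\e\p_i\log\Phi$ and
\[
\langle G\rangle=\e\int dY\int\Phi^2\sum_iG(\xi_i,Y,\beta_i,\mu_i).
\]
Thus $\langle w\rangle=\e\E_{V'}\ell(w)$. For $\chi\in C_c^\infty$ the continuity equation gives $\langle\chi_Y+\beta\chi_\xi\rangle=0$. We insert this in the equality case of \eqref{var} and drop the boundary terms, which are relative entropies. Since $\Phi$ extends to an antisymmetric function, the expectation of a one--particle operator in the state $\Phi$ is at most the trace of its positive part. We obtain
\begin{equation}\label{upper}
F_\e(V')+\tfrac14\big\langle(\beta+2\chi_\xi)^2\big\rangle\le\e\int\Big[\Tr\big(V'+\chi_\xi^2-\chi_Y-H_1\big)_+-\Tr(-H_1)_+\Big]dY.
\end{equation}
By Lemma \ref{lem:weyl}, the right hand side is bounded as $\omega\to0$ with $\e$ fixed, and it tends to $J(V',\chi)$ as $\e,\omega\to0$. The first fact gives uniform integrability. Hence $Z[V']$ and the moments of $\ell(w)$, $w\in C_c^\infty$, converge to those of the Airy lines as $\omega\to0$.

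\begin{lemma}\label{lem:free}\textbf{The free energy.} For the Airy lines and $V',\chi\in C_c^\infty$,
\[
\limsup_{\e\to0}F_\e(V')\le J(V',\tp+\chi),\qquad\lim_{\e\to0}F_\e(V)=J(V,\tp).
\]
The limit shape of $V$ is $(\rho,\rho\tilde v)$.
\end{lemma}

\begin{proof}
The inequality follows from \eqref{upper} and \eqref{approx}. Put $j=\rho\tilde v$. Since $\frac2{3\pi}W_+^{3/2}=W\rho-\frac{\pi^2}3\rho^3$, we have
\[
J(V,\tp)=\int V\rho-\mathcal B(\rho,j)-\int\big[(\rho-\rho_0)\tp_Y+j\tp_\xi\big].
\]
By (R4), $\rho-\rho_0=O(r^{-2}|\xi|^{-1/2})$ and $j=O(r^{-2})$, so the last integral converges absolutely. It vanishes with $\tp_n$ in place of $\tp$, by \eqref{Euler}, and hence it vanishes. Now apply Theorem \ref{thm:QR}(2).
\end{proof}

Convexity and monotonicity of $F_\e$ also give the following crude bound. If $V'$ and $w$ are uniformly bounded and supported in a fixed compact set, then
\begin{equation}\label{crude}
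\e\,\E_{V'}\ell(|w|)\le C,\qquad\E_{V'}e^{\e\ell(|w|)}\le C.
\end{equation}

\subsection{The Cram\'er--Rao inequality}

\begin{proposition}\label{prop:low}\textbf{Law of large numbers and variance bound.} Let $\e\to0$, and let $V'\in C_c^\infty$ tend to $V$ in $C^2$, with supports in a fixed compact set.
\begin{enumerate}
\item Uniformly for $w$ in bounded subsets of $C_c^\infty$, both $\e\E_{V'}\ell(w)$ and $\log\E_{V'}e^{\e\ell(w)}$ tend to $\int w\rho$.
\item Uniformly for $w$ in bounded subsets of a finite--dimensional subspace of $C_c^\infty$,
\[
\Var_{V'}\ell(w)\ge Q(w)-o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{crude}, $F_\e(V'+\sigma w)-F_\e(V+\sigma w)\to0$. Convexity, Lemma \ref{lem:free} and \eqref{second} then give
\[
\limsup\sigma\e\E_{V'}\ell(w)\le\sigma\int w\rho+O(\sigma^2)
\]
for both signs of $\sigma$. This proves the first limit. The second follows because $\log\E_{V'}e^{\e\ell(w)}=\e\E_{V'+\sigma\e^2w}\ell(w)$ for some $\sigma\in[0,1]$. Uniformity follows from compactness.

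For (2) we pass to the finite system. We take $\omega\to0$ so fast that $F_\e(V')$, the measures $w\mapsto\e\E_{V'}\ell(w)$ and the variances in question change by $o(1)$. By \eqref{upper},
\[
\limsup\big\langle(\beta+2\p_\xi\tp_n)^2\big\rangle\le4\big(J(V,\tp_n)-J(V,\tp)\big),
\]
and the right hand side tends to zero with $1/n$. Together with (1) and Lemma \ref{lem:tail}, this gives
\begin{equation}\label{vel}
\langle G\beta^m\rangle\to\int G\rho\,\tilde v^m,\qquad m=0,1,2,
\end{equation}
for every bounded continuous $G(\xi,Y)$ which vanishes for large $|Y|$ and for $\xi\ll0$.

Let $\zeta$ be the primitive in $\xi$, from $-\infty$, of a function in $C_c^\infty$. We transport the optimal pair by the map $\xi\mapsto\xi+\sigma\zeta(\xi,Y)$, applied to each coordinate. The boundary terms in \eqref{var} do not change. Up to an additive constant, $\e$ times the integral over $[-Y_1,Y_1]$ becomes
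\[
a(\sigma)=\Big\langle\frac{\big(\beta+\sigma(\zeta_Y+\beta\zeta_\xi)\big)^2}4+\frac1{(1+\sigma\zeta_\xi)^2}\Big(\mu-\frac{\e\sigma\zeta_{\xi\xi}}{2(1+\sigma\zeta_\xi)}\Big)^2+\mathcal V(\xi+\sigma\zeta,Y)\Big\rangle,
\]
where $\mathcal V=\xi+\omega^2\xi^2-V'$ and the bracket is restricted to $|Y|\le Y_1$. Since $\langle G\mu\rangle=-\frac\e2\langle G_\xi\rangle$, the terms containing $\zeta_{\xi\xi}$ contribute $O(\e^2)$ to $a'(0)$ and $a''(0)$.

By \eqref{var}, $a$ has a minimum at $0$. The identity $a'(0)=0$ reads
\[
2\langle\zeta_\xi\mu^2\rangle=\big\langle\tfrac12\beta(\zeta_Y+\beta\zeta_\xi)+(1-V_\xi)\zeta\big\rangle+o(1).
\]
Comparing with \eqref{vel} and \eqref{Euler}, we get $\langle G\mu^2\rangle\to\frac{\pi^2}3\int G\rho^3$ for all $G\in C_c^\infty$. Hence, for $\zeta\in C_c^\infty(L)$,
\[
a''(0)\to\int\Big[\tfrac12\rho(\zeta_Y+\tilde v\zeta_\xi)^2+2\pi^2\rho^3\zeta_\xi^2-\rho V_{\xi\xi}\zeta^2\Big].
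\]
This limit is the second derivative, along our deformation, of the local functional $\mathcal B-\int V\rho$ of the height function $h$. Here $h_\xi=-\rho$ and $h_Y=\rho\tilde v$. By \eqref{Euler}, $h$ is critical for variations supported in $L$. The limit is therefore the Hessian on the tangent vector $\rho\zeta$, which is $\pi D(\rho\zeta)$ by \eqref{Dir}.

Finally we use the transported pair in \eqref{var} for the potential $V'+\sigma w$:
\[
F_\e(V'+\sigma w)\ge F_\e(V')+\sigma\langle w(\xi+\sigma\zeta,Y)\rangle-a(\sigma)+a(0).
\]
Equality holds at $\sigma=0$, so we may compare second derivatives:
\[
\Var_{V'}\ell(w)\ge2\langle w_\xi\zeta\rangle-a''(0)\to2\int w_\xi\rho\zeta-\pi D(\rho\zeta).
\]
On a finite--dimensional space we choose $\zeta$ linear in $w$, with $\rho\zeta$ close to $\eta_w$ in $H^1_0(\Gamma_+)$. Lemma \ref{lem:lin}(1) completes the proof.
\end{proof}

\section{The random modification of the datum}\label{sec:rand}

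Let $R_*$ be as in Lemma \ref{lem:tail}, and so large that $\overline L$ and the support of $V$ lie in $\{\xi<R_*\}$. Let $\mathfrak c(\xi)$ be a smooth cutoff, equal to $1$ for $\xi\le R_*$ and to $0$ for $\xi\ge R_*+1$. Put
\[
w_0=\mathfrak c\,\p_tV^p\big|_{p=p_0},\qquad w_j=\mathfrak c\,K_j[V;0]\quad(j\ge1).
\]
Let $R_n=R-1/(n+1)$ and $\mathcal R_n=\{-R_n\le\xi\le R_*+1,\ |Y|\le R_n\}$. We take $R$ so large that $V$ and all the $w_j$ are supported in $\mathcal R_0$.

For $n\ge1$ choose a smooth function $m_n^+$, the product of a non--negative function of $Y$ and a non--decreasing function of $\xi$, such that:
\begin{enumerate}
\item $m_n^+$ is supported in $\{\xi\ge-R_n,\ |Y|\le R_n\}$ and does not depend on $\xi$ for $\xi\ge R_*+2$;
\item $\p_\xi m_n^+\ge1$ on $\mathcal R_{n-1}$;
\item The $m_n^+$ are uniformly bounded, and each of their $C^l$ norms grows at most polynomially in $n$.
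\end{enumerate}
Put $m_n=\mathfrak c(\xi-2)\,m_n^+$. Let $\gamma_j,\gamma_n'$ be independent and uniform on $[-1,1]$, and let $c_j>0$ decay so fast that $\sum c_j\|w_j\|_{C^l}<\infty$ for all $l$. We define
\begin{equation}\label{Ups}
\Upsilon=\sum_{j\ge0}c_j\gamma_jw_j+\sum_{n\ge1}2^{-n}\gamma'_nm_n,\qquad V_\delta=V+\delta\Upsilon.
\end{equation}
The first sum contains the directions in which we need the fluctuations. The second serves to control the dependence of these directions on $\Upsilon$.

In this Section, limits are taken first as $\e\to0$ and then as $\delta\to0$. Convergence and boundedness in probability refer to $\Upsilon$ and to this iterated limit. Let $\mathcal E$ be the space of finite linear combinations of the $w_j$, and put
\[
\Delta(w,\tau)=\E_{V_\delta+\e\tau w}\,\ell(w)-\E_{V_\delta-\e\tau w}\,\ell(w)=\int_{-\tau}^\tau\Var_{V_\delta+\e\sigma w}\ell(w)\,d\sigma.
\]

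\begin{proposition}\label{prop:null}\textbf{The variance bound is attained in codimension $g$.} Let $w,w'\in\mathcal E$ and $\tau>0$.
\begin{enumerate}
\item If $U(w)=0$, then $\Var_{V_\delta+\e w'}\ell(w)\to Q(w)$ in probability.
\item In all cases $\Delta(w,\tau)$ is bounded in probability.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a value of $\Upsilon$ and put
\[
\Xi(\sigma)=\delta^{-2}\Big[F_\e(V_\delta+\delta\sigma w)-J(V,\tp)-\delta\int(\Upsilon+\sigma w)\rho\Big].
\]
Then $\Xi''(\sigma)=\Var_{V_\delta+\delta\sigma w}\ell(w)$. By convexity and Proposition \ref{prop:low},
\[
\Xi(0)\ge-o(1),\qquad\Xi''\ge Q(w)-o(1)\quad\text{locally uniformly in }\sigma.
\]
Suppose that $U(w)=0$. We apply Lemma \ref{lem:free} and \eqref{second} with the functions $\sigma\chi_n$ of Lemma \ref{lem:lin}(2), and let $n\to\infty$ last. For each $\sigma$ we find
\[
\Xi(\sigma)\le\int_L\frac{|\Upsilon-i\pi\sigma\D\eta_w|^2}{4\pi^2\rho}+o(1)=C+\sigma Q(w,\Upsilon)+\tfrac12\sigma^2Q(w)+o(1).
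\]
The constant $C=\int_L\Upsilon^2/(4\pi^2\rho)$ is finite by (R3) and does not depend on $\sigma$. By Taylor's formula, for every $n$,
\[
\int_{-n}^n(n-|\sigma|)\big(\Xi''-Q(w)\big)\,d\sigma\le2C+o(1).
\]
The integrand is at least $-o(1)$. So $(n-1)\int_{-1}^1|\Xi''-Q(w)|\le2C+o(1)$, and since $n$ is arbitrary,
\begin{equation}\label{L1}
\int_{-1}^1|\Xi''-Q(w)|\,d\sigma\to0.
\end{equation}

Let $\mathcal N$ be the set of functions $\Upsilon'$ with $|\Var_{V+\delta\Upsilon'}\ell(w)-Q(w)|>\vartheta$. By \eqref{L1} and the reverse Fatou lemma, $\int_{-1}^1\P(\Upsilon+\sigma w\in\mathcal N)\,d\sigma\to0$. A shift by $\sigma w$ changes the law of $\Upsilon$ by $O(|\sigma|)$ in total variation. Hence for $0<\sigma_0<1$
\[
\P\big(\Upsilon+\tfrac\e\delta w'\in\mathcal N\big)\le C\big(\sigma_0+\tfrac\e\delta\big)+\frac1{2\sigma_0}\int_{-1}^1\P(\Upsilon+\sigma w\in\mathcal N)\,d\sigma.
\]
Letting $\sigma_0\to0$ last, we obtain (1).

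For general $w$ we use \eqref{second} with $\chi=0$. It gives $\Xi(\pm3)\le C+o(1)$, and so $\int_{-2}^2\Xi''\le2C+o(1)$, with $C$ independent of $\Upsilon$. Thus the average of $\Delta(w,\tau)$ over the shifts $\Upsilon+\sigma w$, $|\sigma|\le1$, is bounded. Markov's inequality and the same estimate in total variation give (2).
\end{proof}

Let $w_j^\delta$ be the function formed from $V_\delta$ in the same way as $w_j$ is formed from $V$.

\begin{lemma}\label{lem:rem}\textbf{Stability of the directions.} For each $j$ and each $\tau\in\R$,
\[
\log\E_{V_\delta}\exp\big(\tau\,\ell^\circ(w_j^\delta-w_j)\big)\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
We first prove a domination inequality. Let $f\in C_c^\infty$ be supported in $\mathcal R_{n-1}$, with $|f_\xi|\le\tau'\le1$. Put $I=\ell(f)$ and $G=\tau'\ell(m_n^+)$, so that $G\pm I$ are increasing functions of the paths. Let $\E^{I}$ denote the law $\E_{V_\delta}$ tilted by $e^I$. By Lemma \ref{lem:FKG}, the laws $\E^0$ and $\E^I$ lie stochastically between $\E^{-G}$ and $\E^G$. Writing $2I=(G+I)-(G-I)$ and using convexity, we get
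\[
\log\E_{V_\delta}e^{\ell^\circ(f)}\le\E^II-\E^0I\le\E^GG-\E^{-G}G=\tau'\Delta(m_n^+,\tau').
\]
By Lemma \ref{lem:tail} and \eqref{crude}, $\Delta(m_n^+,\tau')=\Delta(m_n,\tau')+O(e^{-c/\e})$, uniformly in $n$.

The function $\sigma\mapsto\e\E_{V_\delta+\sigma m_n}\ell(m_n)$ is non--decreasing, and it is bounded for $|\sigma|\le2$ by \eqref{crude}. The coefficient of $m_n$ in $V_\delta$ is uniform on an interval of length $2^{1-n}\delta$. Therefore the average of $\Delta(m_n,\tau')$ over $\gamma_n'$ is at most $C\tau'2^n/\delta$.

Now we add the terms of \eqref{Ups} to $V$ in turn, taking the first sum as term number zero. The function $w_j$ is obtained from $V$ by finitely many products, derivatives and integrations from the left. Hence
\[
w_j^\delta-w_j=\delta\sum_{n\ge1}f_n,\qquad\operatorname{supp}f_n\subset\mathcal R_{n-1},\qquad\|f_n\|_{C^1}\le Cn^c2^{-n},
\]
with deterministic constants. Apply H\"older's inequality with weights $\lambda_n=6/(\pi n)^2$, and then the domination inequality with $\tau'_n=C|\tau|\delta n^c2^{-n}/\lambda_n$. The non--negative quantity in the statement has average at most
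\[
C\sum_n\lambda_n(\tau_n')^2\,2^n/\delta+O(e^{-c/\e})=O(\delta)+O(e^{-c/\e}).\qedhere
\]
\end{proof}

\section{Identification of the theta function}\label{sec:proof}

We now prove Theorem \ref{thm:main}. Suppose that it fails for some $\mathcal C$, $m$ and $\vartheta$. Proposition \ref{prop:null} and Lemma \ref{lem:rem} are needed only for countably many values of their parameters. By a diagonal choice, we find a sequence $\e,\delta\to0$ and deterministic values of $\Upsilon$ along which these conclusions hold, while $u_{\e,\delta}(p_0+\e\,\cdot)$ stays at distance more than $\vartheta$ from every $u_\Gamma(\cdot\,;z)$. All limits below are taken along this sequence or a subsequence.

\begin{lemma}\label{lem:T}\textbf{The limit of the fluctuations.} There is an entire function $T$ on $\C^g$, positive on $\R^g$, such that
\[
\E_{V_\delta}e^{\ell^\circ(w)}\to e^{Q(w)/2}\,T(U(w)),\qquad w\in\mathcal E.
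\]
The convergence is locally uniform on the complexification of each finite--dimensional subspace.
\end{lemma}

\begin{proof}
The function $G_{\e}(w)=\log\E_{V_\delta}e^{\ell^\circ(w)}$ is convex, and $0\le G_\e(\pm\tau w_j)\le\tau\Delta(w_j,\tau)$. By Proposition \ref{prop:null}(2), it is locally bounded on each finite--dimensional subspace. By Montel's theorem, a subsequence of $e^{G_\e}$ converges to an entire function $e^G$.

The second derivative of $G_\e$ at $w'$ in the direction $w$ is $\Var_{V_\delta+\e w'}\ell(w)$. So $G-Q/2$ is convex, by Proposition \ref{prop:low}(2). By Proposition \ref{prop:null}(1), its Hessian vanishes on a spanning set of directions $w\in\ker U$, at a dense set of points and hence everywhere. A null vector of a positive semidefinite form lies in its kernel. Thus $\p_w(G-Q/2)$ is constant for $w\in\ker U$, and it vanishes at the origin. Therefore $G-Q/2$ depends only on $U(w)$. Finally $U(\mathcal E)=\R^g$, by Lemma \ref{lem:res}.
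\end{proof}

\begin{lemma}\label{lem:limtau}\textbf{The limit of the tau function.} After division by the exponential of an affine function of $s$, the series $Z[V_\delta(\e s)]$ converges coefficientwise to
\[
\mathcal T(s)=\exp\Big(\tfrac12\sum q_{ij}s_is_j\Big)\,T\Big(\sum s_jU_j\Big).
\]
In particular $\mathcal T$ is a KP tau function.
\end{lemma}

\begin{proof}
We have
\[
\frac{Z[V_\delta(\e s)]}{Z[V_\delta]}=\E_{V_\delta}\exp\Big(\sum_js_j\,\ell(K_j[V_\delta;\e])+\frac\e2\sum_{i,j}s_is_j\,\ell(\p_{t_i}\p_{t_j}V_\delta)+\cdots\Big),
\]
where the omitted terms carry higher powers of $\e$. By Lemma \ref{lem:tail}, all the test functions may be multiplied by $\mathfrak c$. By Proposition \ref{prop:low}(1), in every $L^p$ the quadratic term tends to $\frac12\sum s_is_j\int\rho\,\p_jK_i$, and the omitted terms tend to zero. For the same reason, centering and setting $\e=0$ in $K_j[V_\delta;\e]$ produces $\ell^\circ(w_j^\delta)$ with an error tending to zero. By Lemma \ref{lem:rem} we may replace $w_j^\delta$ by $w_j$. Lemmas \ref{lem:T} and \ref{lem:res} now give the limit. The Hirota equations of Lemma \ref{lem:tau} are unaffected by the normalization and pass to the limit.
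\end{proof}

\begin{lemma}\label{lem:theta}\textbf{The Fay identity determines $T$.} There are $z,\nu\in\R^g$ and $C>0$ such that $T(\alpha)=Ce^{\nu\cdot\alpha}\theta(\alpha+z)$.
\end{lemma}

\begin{proof}
Put $[z]=(z,z^2/2,\dots)$. Every KP tau function satisfies the Fay identity \cite{AvM}
\[
\sum_{\mathrm{cyc}(2,3,4)}(z_1-z_2)(z_3-z_4)\,\mathcal T(s-[z_1]-[z_2])\,\mathcal T(s-[z_3]-[z_4])=0.
\]
Insert the form of $\mathcal T$, use \eqref{expand}, and cancel the common factors. With $A_i=A(P_i)$ we obtain
\begin{equation}\label{fay}
\sum_{\mathrm{cyc}(2,3,4)}E(P_1,P_2)E(P_3,P_4)\,T(\alpha+A_1+A_2)\,T(\alpha+A_3+A_4)=0
\end{equation}
for all $\alpha\in\C^g$ and all $P_i$ near $P_0$. Assume $g\ge1$, since otherwise there is nothing to prove. As $T$ is entire, \eqref{fay} holds for all $P_i$ in the universal cover of $\Gamma$.

Let $\gamma$ be the deck transformation of $a_l$ or $b_l$, and let $B_\gamma$ be the corresponding period, $2\pi ie_l$ or $Be_l$. Then $E(P,\gamma P)=0$ and
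\[
E(\gamma P,P')=c_\gamma(P)\,e^{\lambda(A(P'))}E(P,P'),
\]
where $c_\gamma$ does not vanish, $\lambda=0$ for $a_l$, and $\lambda(\alpha)=\alpha_l$ for $b_l$ \cite{Fay}. Take $P_2=\gamma P_1$ in \eqref{fay}. The first term disappears. The other two say that the meromorphic function
\[
\alpha\mapsto e^{\lambda(\alpha)}\,T(\alpha+B_\gamma)/T(\alpha)
\]
is invariant under translation by $A_3-A_4$. The tangents to $A(\Gamma)$ span $\C^g$, so this function is constant. Hence
\[
T(\alpha+2\pi ie_l)=c_l'\,T(\alpha),\qquad T(\alpha+Be_l)=c_l\,e^{-\alpha_l}\,T(\alpha).
\]
Since $T$ is positive on $\R^g$, we have $c_l>0$ and $c'_l=e^{2\pi i\nu_l}$ with $\nu_l$ real. The function $e^{-\nu\cdot\alpha}T(\alpha)$ therefore has a Fourier expansion $\sum t_ne^{n\cdot\alpha}$. The second relation says that $t_{n+e_l}$ is a fixed positive multiple of $e^{(Bn)_l}t_n$. Thus $t_n=t_0\exp(\frac12n\cdot Bn+n\cdot z)$ with $z$ real.
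\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
For $s$ in a compact subset of $\R^3$, Taylor's formula gives
\[
\e^{-1}\big(V_\delta^{p_0+\e s}-V_\delta\big)=s_1w_1^\delta+s_2w_2^\delta+s_3w_0^\delta+f(s)+\e f'(s).
\]
Here $f(s)$ is linear in $s$, bounded, and supported in $\{\xi\ge R_*\}$. The remainder $f'(s)$ converges in $C_c^\infty$, with its $s$--derivatives, to a quadratic polynomial in $s$. Lemmas \ref{lem:tail}, \ref{lem:rem}, \ref{lem:T} and Proposition \ref{prop:low}(1) control the exponential moments of all the terms. So we may differentiate under the expectation and pass to the limit. It follows that $\log Z[V_\delta^{p_0+\e s}]$, minus an affine function, converges locally uniformly with all derivatives to a real analytic function on $\R^3$.

By Lemmas \ref{lem:tau} and \ref{lem:limtau}, the Taylor series of this limit is that of $\log\mathcal T(s_1,s_2,s_3,0,\dots)$, up to affine terms. The two functions thus agree up to affine terms. Apply $2\p_{s_1}^2$. Theorem \ref{thm:QR}(1) and Lemma \ref{lem:theta} give $u_{\e,\delta}(p_0+\e\,\cdot)\to u_\Gamma(\cdot\,;z)$ in $C^m(\mathcal C)$. This contradicts the choice of the sequence.
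\end{proof}

\section{Existence of regular limit shapes of any genus}\label{sec:ex}

To prove Theorem \ref{thm:genus}, we construct the flow first and then read off the potential.

\smallskip

\textbf{The model of a cusp.} Let $X+2kY=k^3$ with $k=a+ib$, that is,
\[
X=-2a(a^2+b^2),\qquad Y=(3a^2-b^2)/2.
\]
This map has a fold along $b=0$, except at $k=0$. It sends $\{b>0\}$ diffeomorphically onto the complement of the cusp $\{Y\ge0,\ |X|\le2(2Y/3)^{3/2}\}$. The function $S=kX+k^2Y-k^4/4$ satisfies (R2) with $V=0$. The height function is $-\im S/\pi=2ab^3/\pi$.

Inside the cusp the cubic has real roots $k_1\le k_2\le k_3$. We extend $\varphi=\re S$ by $(S(k_1)+S(k_2))/2$ for $X\ge0$, and by $(S(k_2)+S(k_3))/2$ for $X\le0$. This extension is Lipschitz, and it is smooth across the two sides of the cusp. In the two halves, $W$ equals $-(k_1-k_2)^2/4$ and $-(k_2-k_3)^2/4$. By scaling, $|W|^{-1/2}$ is integrable near the tip. The reflection $Y\mapsto-Y$, $k\mapsto-\bar k$ gives a model in which the cusp closes.

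\smallskip

\textbf{The flow.} Take $g$ small closed lenses inside $\{\xi<0\}$, lying in disjoint horizontal strips. Each lens is bounded by two graphs over an interval of the $Y$--axis, and near its two tips it is a translate of one of the two models. Let $L$ be the complement of the lenses in $\{\xi<0\}$. Choose a continuous function $h$ such that:
\begin{enumerate}
\item $h=h_0:=\frac2{3\pi}(-\xi)_+^{3/2}$ outside small neighbourhoods of the lenses;
\item $h$ is constant on each lens, and it is smooth with $h_X<0$ on $L$;
\item Near each tip, $h$ differs from the model height by a constant;
\item Along the sides of a lens, $h$ differs from its value on the lens by $\pm d^{3/2}$ times a smooth positive function, where $d$ is the horizontal distance to the lens.
\end{enumerate}
To obtain $h$, give it on each lens the value of $h_0$ at the centre, prescribe it by (3) and (4) near the lens, and interpolate monotonically in $X$.

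Put $\rho=-h_X$, $v=h_Y/\rho$ and $k=-v/2+i\pi\rho$. The functions $\rho^2$ and $v$ are smooth up to the sides. Near a side we use $(Y,d^{1/2})$ as coordinates on the double of $L$. In these coordinates $(dX+2k\,dY)/d^{1/2}$ is smooth and non--degenerate, so the complex structure extends smoothly and $\Pi$ is a fold. Near the tips and near the parabola, $k$ itself is a holomorphic coordinate. Adding the point $k=\infty$, we obtain an M--curve of genus $g$ which satisfies (R1).

\smallskip

\textbf{The potential.} Define $\varphi$ on $L$ by integrating $\varphi_X=-v/2$ from the far left, where we set $\tp=0$. Across each lens we prescribe an increment which is smooth in $Y$ and agrees with the model near the tips. Put $V=\pi^2\rho^2-\varphi_X^2+\varphi_Y$ on $L$. Then (R2) holds, with $\im S=-\pi h$. The potential $V$ is smooth up to the sides. Near a tip, $\varphi$ differs from the model by a smooth function of $Y$, so $V$ is a smooth function of $Y$ there.

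Extend $\varphi$ into each lens as a Lipschitz function, following the model near the tips and smoothly across the sides. Extend $V$ smoothly, keeping it a function of $Y$ near the tips. Just inside the sides, $W$ continues $\pi^2\rho^2$ smoothly, so it is negative and comparable to the distance from the side. By lowering $V$ on a compact subset of the interior of the lens, we make $W$ negative and bounded away from zero on the remaining part.

To the right of the neighbourhoods of the lenses, $\tp$ is a compactly supported function of $Y$ alone. We cut it off smoothly in $\{\xi>0\}$ and define $V$ there by the condition $W=-\xi$. Now $V\in C_c^\infty(\R^2)$, $\tp$ has compact support, and (R3) and (R4) hold. This proves Theorem \ref{thm:genus}.\qed

\appendix

\section{Estimates for the non--intersecting paths}

We work with the finite system of Section \ref{sec:low}. The first two Lemmas are uniform in $\omega$ and pass to the Airy lines. In these two Lemmas the potentials are bounded and smooth, and they vanish for large $|Y|$ and for $\xi\ll0$.

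\begin{lemma}\label{lem:FKG}\textbf{Monotonicity.} If $\p_\xi(V'-V'')\ge0$, then the law $\E_{V'}$ stochastically dominates $\E_{V''}$.
\end{lemma}

\begin{proof}
Discretize $Y$ on a long interval and fix the endpoints. The law of the paths is then a product of Gaussian transition densities and one--particle weights, restricted to the sublattice of ordered configurations. Such a density satisfies the FKG lattice condition \cite{Pr}. The ratio of the two densities is increasing, so one law dominates the other. Now refine the mesh and let the interval grow.
\end{proof}

\begin{lemma}\label{lem:tail}\textbf{Absence of paths on the right.} Let $C_0=1+\int_\R\sup_Y|V_\xi|\,d\xi$ and $R_*\ge C_0+2$. Suppose that $\p_\xi V'\le\alpha(\xi)$, where $\alpha\ge0$ and $\int_\R\alpha\le C_0$. Let $w$ vanish for large $|Y|$ and for $\xi\le R_*$, and let it grow at most polynomially. Then, under $\E_{V'}$, each $L^p$ norm of $\ell(w)$ is $O(e^{-c/\e})$. If $w$ is bounded, then also $\E_{V'}e^{|\ell(w)|}=1+O(e^{-c/\e})$.
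\end{lemma}

The hypothesis holds for all the potentials used in Sections \ref{sec:low}--\ref{sec:proof} once $\e$ and $\delta$ are small.

\begin{proof}
Let $\hat\alpha$ be the primitive of $\alpha$ from $-\infty$. We compare $V'$ with the potential $\hat\alpha(\xi)$, switched on for a longer and longer time. By Lemma \ref{lem:FKG}, the configuration at any $Y$ is dominated by the ground state of $N$ fermions for $H_1-\hat\alpha$. The first $N$ eigenvalues of this operator are negative. By the Feynman--Kac formula, the density of that state is therefore at most
\[
e^{-(H_1-\hat\alpha)/\e}(\xi,\xi)\le(4\pi\e)^{-1/2}\exp\big((C_0+\tfrac1{12}-\xi)/\e\big).
\]
The state is determinantal with a projection kernel. So the number of its particles above $R_*+n$ is a sum of independent Bernoulli variables, with mean at most $e^{-(n+1)/\e}$. The two assertions follow from the inequalities of Minkowski and Jensen.
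\end{proof}

\begin{lemma}\label{lem:weyl}\textbf{The Weyl law.} For $f\in C_c^\infty(\R)$, the quantity
\[
\e\big[\Tr(f-H_1)_+-\Tr(-H_1)_+\big]
\]
is bounded for $\e,\omega\le1$, uniformly for $f$ in bounded sets. As $\e,\omega\to0$, it tends to $\frac2{3\pi}\int_\R\big[(f-\xi)_+^{3/2}-(-\xi)_+^{3/2}\big]d\xi$.
\end{lemma}

\begin{proof}
The quantity equals $\int_0^1d\sigma\int f(\xi)\,\e P_\sigma(\xi,\xi)\,d\xi$, where $P_\sigma$ is the projection on the negative spectrum of $H_1-\sigma f$. The potential of this operator is at least $\xi-C$. By the Feynman--Kac formula, for each $\tau>0$ the function $\e\,e^{-\tau(H_1-\sigma f)}(\xi,\xi)$ is locally bounded and tends to $(4\pi\tau)^{-1/2}e^{-\tau(\xi-\sigma f)}$. The continuity theorem for Laplace transforms gives $\e P_\sigma(\xi,\xi)\to(\sigma f-\xi)_+^{1/2}/\pi$, locally boundedly. It remains to integrate in $\xi$ and $\sigma$.
\end{proof}

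\end{document}
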